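# The Bost conjecture for coarsely embeddable groups and the Baum–Connes conjecture for mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bost conjecture, with coefficients and for every unconditional completion, for all countable groups that coarsely embed into Hilbert space and for directed colimits of such groups. Hence every such group with the rapid decay property satisfies the Baum–Connes conjecture. This includes the mapping class groups of orientable surfaces of finite type and all hierarchically hyperbolic groups. The new ingredient holds for every countable group: the K-theory of an unconditional crossed product is unchanged when the coefficients $A$ are replaced by $C(Y,A)$, for a compact convex $G$-space $Y$.

## 1. Introduction

Let $G$ be a countable group. The Baum–Connes conjecture for $G$ asserts that the assembly map
$$\mu_r\colon K_*^{\rm top}(G)\to K_*(C_r^*G)$$
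is bijective. The gamma element method, in Kasparov's form [Ka] or in Nishikawa's localized form [Ni], has two halves. The existence of $\gamma$ gives injectivity. Surjectivity then means that $\gamma$ acts as the identity. Injectivity is known for every group that coarsely embeds into Hilbert space [Yu, STY], but surjectivity has required much more special geometry.

Lafforgue [L1] approached surjectivity through Banach algebras. An *unconditional completion* $\mathcal A(G)$ is the completion of $\mathbb C[G]$ in a submultiplicative norm such that $|f|\le |f'|$ implies $\|f\|\le\|f'\|$. An example is $\ell^1(G)$. For a separable $G$-C\*-algebra $A$ there is an assembly map
$$\mu_{\mathcal A}^A\colon K_*^{\rm top}(G;A)\to K_*(\mathcal A(G,A)),$$
and the *Bost conjecture* asserts that it is bijective. If $G$ has the rapid decay property (RD), the Bost conjecture for a suitable completion implies the Baum–Connes conjecture.

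### Previous results

- Both conjectures hold with coefficients for a-T-menable groups [HK, L1].
- Lafforgue [L1] proved the Bost conjecture for groups acting properly on certain nonpositively curved spaces. These include symmetric spaces of noncompact type and weakly geodesic, uniformly locally finite, strongly bolic spaces. With RD this gives the Baum–Connes conjecture for hyperbolic groups [L1, MY] and for certain relatively hyperbolic groups [LD]. For hyperbolic groups it also holds with coefficients [L3].
- The $\ell^1$ Bost conjecture with coefficients passes to directed colimits [BEL]. Alekseev and Finn-Sell [AF] proved the Baum–Connes conjecture for lacunary hyperbolic groups with RD, under a growth condition on injectivity radii.
- For mapping class groups $\mu_r$ is injective [Ki, Ha], and for braid groups it is bijective [Sc]. To my knowledge, surjectivity was not known for any surface of genus at least three.

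A counterexample to the Baum–Connes conjecture, built from groups containing expanders, was announced in [OA]; see the account in [AF].

### New results

Let $\mathcal E$ be the class of countable groups that are directed colimits of countable groups coarsely embeddable into Hilbert space. The connecting homomorphisms need not be injective.

**Theorem A.** *If $G\in\mathcal E$, then $\mu^A_{\mathcal A}$ is bijective for every unconditional completion $\mathcal A(G)$ and every separable $G$-C\*-algebra $A$.*

This applies to every exact group. Examples are groups of finite asymptotic dimension [HR], countable linear groups [GHW] and $\mathrm{Out}(F_n)$ [BGH].

**Theorem B.** *Every group in $\mathcal E$ with property RD satisfies the Baum–Connes conjecture.*

**Corollary.** *The Baum–Connes conjecture holds for all subgroups of the following groups:*

1. *mapping class groups of orientable surfaces of finite type;*
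2. *hierarchically hyperbolic groups and, more generally, coarse median groups of finite rank;*
3. *finitely generated groups hyperbolic relative to finitely many coarsely embeddable subgroups with RD.*

*It also holds for every lacunary hyperbolic group with RD. If $G$ is any torsion-free group covered by these statements, then $C_r^*G$ has no idempotents other than $0$ and $1$.*

Theorem B concerns trivial coefficients, and it says nothing about groups without RD, such as $SL_3(\mathbb Z)$.

The main step needs no hypothesis on the group.

**Theorem C.** *Let a countable group $G$ act by affine homeomorphisms on a nonempty metrizable compact convex subset $Y$ of a locally convex space. For every unconditional completion and every $G$-Banach algebra $A$, the inclusion of constant functions induces an isomorphism*
$$K_*(\mathcal A(G,A))\longrightarrow K_*(\mathcal A(G,C(Y,A))).$$

### The idea

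The de Rham complex of $Y$ has Euler characteristic one, so it should give a transfer map that undoes the inclusion of constants. Since $Y$ is infinite-dimensional, there are two obstacles: the complex has infinitely many degrees, and it has no evident compactness.

We construct norms on $k$-forms for which exterior multiplication is bounded independently of $k$, while the Poincaré homotopy operator has norm $O(k^{-1/2})$. This lets us cut the complex off in a high degree $n$. We then choose a metric for which $Y$ is compact and the relevant group elements act with norm at most $2$ in degrees up to $n$. The truncated complex has a compact contraction and gives the transfer.

Passing to a convex $G$-space is Higson's idea [Hi], used there to prove injectivity. Transfers along contractible spaces are familiar from the Farrell–Jones conjecture [BLR]. The use of Banach representations to get past property (T) is due to Lafforgue.

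## 2. Conventions

A *$G$-Banach algebra* is a complex Banach algebra on which $G$ acts by isometric automorphisms. Fix an unconditional completion. For a Banach space $B$, let $\mathcal A(G,B)$ be the completion of the space of finite sums $\sum b_g\,g$ in the norm $\big\|\sum\|b_g\|\,g\big\|_{\mathcal A}$. If $B$ is a $G$-Banach algebra, this is a Banach algebra with product $(b\,g)(b'g')=b\,g(b')\,gg'$. Write
$$\mathsf K_*(B)=K_*(\mathcal A(G,B)).$$

The functor $\mathcal A(G,-)$ preserves short exact sequences, because coefficients can be lifted one at a time with almost the same norm. Also $\mathcal A(G,C([0,1],B))$ maps to $C([0,1],\mathcal A(G,B))$. Thus $\mathsf K_*$ has six-term exact sequences and is invariant under equivariant homotopy. In particular it has mapping cone sequences, and $\mathsf K_0(B)\cong\mathsf K_1(C_0(\mathbb R,B))$ naturally.

The symbol $\odot$ denotes the algebraic tensor product. An operator is *approximable* if it is a norm limit of finite rank operators.

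## 3. A norm on exterior powers

Let $V$ be a real normed space. Call $\xi=(\xi_1,\dots,\xi_N)\colon V\to\mathbb R^N$ *$k$-admissible* if $\xi_i\in V^*$ and $\sum\|\xi_i\|^2\le k$. Here $N$ is arbitrary. For $k\ge1$ and $\mathbf v$ in the algebraic exterior power $\Lambda^kV$, put
$$|\mathbf v|=\sup\{\|(\Lambda^k\xi)\mathbf v\| : \xi\text{ is $k$-admissible}\},$$
using the standard Euclidean norm on $\Lambda^k\mathbb R^N$. On $\Lambda^0V=\mathbb R$ use the absolute value.

**Lemma 1.** *Let $k\ge1$, $\mathbf v\in\Lambda^kV$ and $\mathbf w\in\Lambda^{k-1}V$. Then:*

(a) *$|(\Lambda^kL)\mathbf v|\le\|L\|^k|\mathbf v|$ for bounded $L\colon V\to V$;*

(b) *$|\iota_\phi\mathbf v|\le\|\phi\|\,|\mathbf v|$ for $\phi\in V^*$, where $\iota_\phi$ is contraction;*

(c) *$|v\wedge\mathbf w|\le\sqrt{ek}\,\|v\|\,|\mathbf w|$ for $v\in V$.*

*Proof.* (a) If $\|L\|\le1$ and $\xi$ is $k$-admissible, so is $\xi L$.

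(b) Suppose $\|\phi\|=1$. If $\xi$ is $(k-1)$-admissible, then $\xi'=(\phi,\xi)$ is $k$-admissible. We obtain $(\Lambda^{k-1}\xi)\iota_\phi\mathbf v$ from $(\Lambda^k\xi')\mathbf v$ by contracting with the first coordinate functional and projecting onto $\Lambda^{k-1}\mathbb R^N$. Neither operation increases the Euclidean norm.

(c) If $\xi$ is $k$-admissible, then
$$\|\xi(v)\wedge(\Lambda^{k-1}\xi)\mathbf w\|\le\sqrt k\,\|v\|\,\|(\Lambda^{k-1}\xi)\mathbf w\|.$$
This settles $k=1$. For $k\ge2$ the map $\sqrt{(k-1)/k}\,\xi$ is $(k-1)$-admissible. So the last factor is at most $(k/(k-1))^{(k-1)/2}|\mathbf w|\le\sqrt e\,|\mathbf w|$. ∎

By (c), $|\cdot|$ is finite. It is a norm because $V^*$ separates points. The factor $\sqrt k$ in (c) is a form of Hadamard's determinant inequality. A factor of order $k$ would not suffice below.

## 4. The de Rham complex of a space of measures

No group acts in this section. Let $X$ be a nonempty totally disconnected compact metrizable space, and let $Y=\mathrm{Prob}(X)$ with the weak\* topology.

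Fix $0<\theta<1$ and finite partitions $\mathcal U_0,\mathcal U_1,\dots$ of $X$ into nonempty clopen sets. Assume that each refines the previous one, and that every clopen partition is refined by some $\mathcal U_j$. For $x\ne x'$ put $\operatorname{dist}(x,x')=\theta^j$, where $j$ is the least index such that $\mathcal U_j$ separates $x$ and $x'$.

Let $V$ be the space of finite real signed measures on $X$ of total mass zero, with the Kantorovich norm
$$\|v\|=\sup\Big\{\int f\,dv: \operatorname{Lip}(f)\le1\Big\}.$$
The following properties are immediate.

- The differences $y-y'$ of points of $Y$ span $V$ and have norm at most $1$.
- For $U\in\mathcal U_j$, the functional $v\mapsto v(U)$ has norm at most $\theta^{-j}$.
- A Lipschitz map $r\colon X\to X$ acts on $V$ with norm at most $\operatorname{Lip}(r)$, and $\|r_*y-y\|\le\sup_x\operatorname{dist}(rx,x)$ for $y\in Y$.

### Forms

Write $y_U$ for the function $y\mapsto y(U)$. The functions $y_U$ with $U\in\mathcal U_j$ map $Y$ onto the finite-dimensional simplex $\Delta_j=\mathrm{Prob}(\mathcal U_j)$. Let $\Omega^k$ be the union over $j$ of the pullbacks of smooth complex $k$-forms on the closed simplices $\Delta_j$. This space does not depend on the partitions.

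A form $\omega\in\Omega^k$ assigns to each $y\in Y$ a real-linear map $\omega(y)\colon\Lambda^kV\to\mathbb C$. Put
$$\|\omega\|=\sup\{|\omega(y)(\mathbf v)|: y\in Y,\ |\mathbf v|\le1\}.$$
Lemma 1(b) gives
$$\|dy_U\wedge\omega\|\le\theta^{-j}\|\omega\|\qquad(U\in\mathcal U_j).\tag{1}$$
In particular the norm is finite.

Call $\psi\colon Y\to Y$ *elementary* if it is a finite convex combination of constant maps and maps $r_*$ with $r$ Lipschitz. It has a bounded linear part $L\colon V\to V$. Each $y_U\circ\psi$ is an affine function of finitely many coordinates, so $\psi^*$ preserves $\Omega^k$. By Lemma 1(a),
$$\|\psi^*\omega\|\le\|L\|^k\|\omega\|.\tag{2}$$

For elementary $\psi_0,\psi_1$, let $\psi_s=(1-s)\psi_0+s\psi_1$, with linear part $L_s$. Define $h\colon\Omega^k\to\Omega^{k-1}$ by
$$(h\omega)(y)(\mathbf w)=\int_0^1\omega(\psi_sy)\big((\psi_1y-\psi_0y)\wedge(\Lambda^{k-1}L_s)\mathbf w\big)\,ds,$$
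and let $h=0$ on $\Omega^0$. Then $dh+hd=\psi_1^*-\psi_0^*$. This is the usual homotopy formula, since for a given $\omega$ everything is pulled back from one simplex $\Delta_j$. By Lemma 1,
$$\|h\omega\|\le\sqrt{ek}\;\sup_y\|\psi_1y-\psi_0y\|\int_0^1\|L_s\|^{k-1}ds\;\|\omega\|.\tag{3}$$

Write $H$ for this operator when $\psi_0$ is constant and $\psi_1$ is the identity. Here $L_s=s$, so for $k\ge1$,
$$dH+Hd=1\quad\text{and}\quad\|H\|\le\sqrt{e/k}\qquad\text{on }\Omega^k.\tag{4}$$
This bound does not depend on $\theta$ or on the partitions.

### Completions

Let $E^k$ be the completion of $\Omega^k$. Its elements are still functions of $(y,\mathbf v)$, continuous in $y$. Let $Z^k\subset E^k$ be the closure of the closed forms in $\Omega^k$. Thus $Z^0=\mathbb C$.

The operator $d$ is closable. Indeed, suppose $\omega_i\to0$ in $E^k$ and $d\omega_i\to\omega'$ in $E^{k+1}$. By Stokes' theorem, $\omega'$ has integral zero over every affine simplex $[y_0,\dots,y_{k+1}]$ in $Y$. Shrinking this simplex homothetically towards any $y\in Y$ shows that $\omega'(y)$ vanishes on $(y_1-y_0)\wedge\dots\wedge(y_{k+1}-y_0)$. These vectors span $\Lambda^{k+1}V$, so $\omega'=0$.

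Let $D^k\subset E^k$ be the domain of the closure of $d$, with the graph norm. Then $Z^k\subset D^k$ and $dD^k\subset Z^{k+1}$. Passing to limits in the homotopy formula shows that $H$ maps $Z^{k+1}$ into $D^k$ with $dH=1$, and that $1-Hd$ maps $D^k$ into $Z^k$. Hence
$$0\to Z^k\to D^k\xrightarrow{\,d\,}Z^{k+1}\to0\tag{5}$$
is exact for every $k\ge0$. We need a splitting of (5) with a compactness property.

**Lemma 2.** *There are operators $R_i\colon\Omega^k\to\Omega^k$ and $S_i\colon\Omega^k\to\Omega^{k-1}$, for $i\ge1$, with $dR_i=R_id$ and $dS_i+S_id=1-R_i$, such that for each $k$:*

(a) *$\|R_i\|\le1$, and $R_i\to1$ strongly on $E^k$;*

(b) *$\|S_i\colon E^k\to E^{k-1}\|\to0$;*

(c) *$R_i$ is approximable as an operator $E^k\to D^k$.*

*Proof.* Fix $i$ and put $\eta=\theta^i$. Let $r\colon X\to X$ send each member of $\mathcal U_i$ to a chosen point in it. Then $r$ is $1$-Lipschitz and moves points by at most $\eta$. Identify $\Delta=\Delta_i$ with $\mathrm{Prob}(r(X))\subset Y$. For $z\in\Delta$ put
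$$\psi_z(y)=(1-\eta)r_*y+\eta z.$$
This elementary map has linear part of norm at most $1$, and it moves points by at most $2\eta$. Let $h_z$ be the homotopy operator from $\psi_z$ to the identity. Choose a smooth probability density $\chi$ on the affine span of $\Delta$, supported in $\Delta$, and set
$$R_i=\int\psi_z^*\,\chi(z)\,dz,\qquad S_i=\int h_z\,\chi(z)\,dz.$$

The two identities follow by integration. By (2) and (3), $\|R_i\|\le1$ and $\|S_i\|\le2\sqrt{ek}\,\theta^i$. If $\omega$ comes from $\Delta_j$ and $i\ge j$, then
$$(\psi_z^*\omega)(y)=(1-\eta)^k\,\omega((1-\eta)y+\eta z).$$
So $R_i\omega\to\omega$. This proves (a) and (b).

For (c), let $\omega_\Delta$ be the restriction of $\omega$ to $\Delta$. A change of variables shows that $R_i\omega$ is the pullback of the following form on $\Delta$:
$$p\longmapsto(1-\eta)^k\eta^{-\dim\Delta}\int_\Delta\chi\Big(\frac{z-(1-\eta)p}{\eta}\Big)\,\omega_\Delta(z)\,dz.$$
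Restriction is bounded from $E^k$ to continuous forms on $\Delta$. By (1), pullback is bounded from the $C^1$ norm on $\Delta$ to $D^k$. Approximating the smooth kernel by polynomials in $C^1(\Delta\times\Delta)$ gives (c). ∎

**Proposition 3.**

(a) *For each $k\ge1$ there is a bounded operator $Q\colon Z^k\to D^{k-1}$ with $dQ=1$ which, as an operator $Z^k\to E^{k-1}$, is compact and has norm at most $2/\sqrt k$.*

(b) *For each $k\ge0$, every compact operator from a Banach space into $Z^k$ is approximable.*

*Proof.* (a) Put $\varepsilon=(2-\sqrt e)/\sqrt k$. After passing to a subsequence, assume $\|S_i\|\le\varepsilon4^{-i}$ on $E^k$. On $Z^k$ define $P_0=1$ and $P_i=(1-R_i)P_{i-1}$. Then $\|P_i\|\le2^i$, so $\|S_iP_{i-1}\|\le\varepsilon2^{-i}$. Moreover $S_iP_{i-1}$ takes values in $D^{k-1}$, and $dS_iP_{i-1}=P_i$. Put
$$Q_m=R_1H+\sum_{i=1}^{m-1}R_{i+1}S_iP_{i-1}+S_mP_{m-1}.$$
Since $R_{i+1}P_i=P_i-P_{i+1}$, we have
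$$dQ_m=\sum_{i=0}^{m-1}(P_i-P_{i+1})+P_m=1.$$
As operators into $E^{k-1}$, the $Q_m$ converge in norm to
$$Q=R_1H+\sum_{i\ge1}R_{i+1}S_iP_{i-1}.$$
This operator is compact by Lemma 2(c). By (4), its norm is at most $\sqrt{e/k}+\varepsilon=2/\sqrt k$. Since $d$ is closed, $Q$ takes values in $D^{k-1}$ and $dQ=1$.

(b) The case $k=0$ is trivial. For $k\ge1$, the operator $R_i=dR_iH$ on $Z^k$ is approximable by Lemma 2(c). If $T$ is a compact operator into $Z^k$, then $R_iT\to T$ in norm by Lemma 2(a). ∎

## 5. Proof of Theorem C

The heart of the proof is the following special case.

**Proposition 4.** *Let $X$ be a nonempty totally disconnected compact metrizable $G$-space, and let $Y=\mathrm{Prob}(X)$. Then $\mathsf K_*(A)\to\mathsf K_*(C(Y,A))$ is injective for every $G$-Banach algebra $A$.*

*Proof.* By suspension it suffices to treat $\mathsf K_1$. By split exactness, $\mathsf K_1(A)$ injects into $\mathsf K_1$ of the unitization of $A$. So we may assume that $A$ is unital with $\|1\|=1$.

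Take a class in the kernel. After replacing $A$ by a matrix algebra over it, the class is represented by an invertible element of $\mathcal A(G,A)$ that is joined to $1$ by a path of invertibles in $\mathcal A(G,C(Y,A))$.

**Step 1: the choices.** Let $\mathcal R$ be the algebraic crossed product $(A\odot\Omega^0)\rtimes G$, with the norm of $\mathcal A(G,C(Y,A))$. Polynomials in the functions $y_U$ are dense in $C(Y)$. We can therefore approximate the path and its inverse by piecewise linear paths $u_t,v_t\in\mathcal R$, $0\le t\le1$, with the following properties.

- All coefficients are polynomials over $A$ in the $y_U$, with $U$ in one clopen partition $\mathcal U_0$.
- The coefficients of $u_0$ and $v_0$ are constant, $u_0$ represents the given class, and $u_1=1$.
- For all $t$,
$$\|u_tv_t-1\|\le\tfrac18,\qquad\|v_tu_t-1\|\le\tfrac18.\tag{6}$$

Fix polynomial expressions for the coefficients at the vertices of the two paths, and interpolate them linearly. Let $\partial_U$ denote differentiation of these polynomials with respect to $y_U$. Choose $C\ge1$ such that
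$$\|w\|\le C,\qquad\sum_{U\in\mathcal U_0}\|\partial_Uw\|\le C\qquad(w=u_t,\ v_t).$$
Let $\Sigma_0\subset G$ be a finite symmetric set containing the identity and the supports of all the elements $u_t$, $v_t$, $u_tv_t$, $v_tu_t$, $\partial_Uu_t$, $\partial_Uv_t$.

Now choose, **in this order**, an integer $n$ and a number $0<\theta<1$ with
$$\sqrt n\ge128\,C^2,\qquad\theta^{-n}\le2.\tag{7}$$

Exhaust $G$ by finite symmetric sets $\Sigma_0\subset\Sigma_1\subset\cdots$. Extend $\mathcal U_0$ to a sequence of partitions as in Section 4, such that $\mathcal U_{j+1}$ refines $g\,\mathcal U_j$ for all $g\in\Sigma_j$. If $g\in\Sigma_m$ and $\mathcal U_j$ separates $gx$ from $gx'$, then $\mathcal U_{j+m+1}$ separates $x$ from $x'$. So $g$ is $\theta^{-m-1}$-Lipschitz.

By (2), the operators $\rho_g=(g^{-1})^*$ form a representation of $G$ by bounded operators on each $E^k$, commuting with $d$, and
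$$\|\rho_g\|\le2\quad\text{on }E^k\qquad(g\in\Sigma_0,\ k\le n).\tag{8}$$

**Step 2: operators with coefficients.** For Banach spaces $M,N$, norm $A\odot\mathcal L(M,N)$ by its action $A\otimes_\varepsilon M\to A\otimes_\varepsilon N$ on injective tensor products. Here $A$ acts on itself by left multiplication. Let $\mathbb L(M,N)$ be the completion. The group $G$ acts isometrically on it through the factor $A$ alone. Put
$$\mathbb B(M,N)=\mathcal A(G,\mathbb L(M,N)),\qquad\mathbb B(M)=\mathbb B(M,M).$$
The rule $(a\otimes T)g\cdot(a'\otimes T')g'=(a\,g(a')\otimes TT')gg'$ defines a composition for which these norms are submultiplicative. Note that $\mathbb B(\mathbb C)=\mathcal A(G,A)$.

Let $\mathbb K(M,N)\subset\mathbb B(M,N)$ be the closed span of the elements $(a\otimes T)g$ with $T$ of finite rank. These subspaces form an ideal for composition. We write $\equiv$ for equality modulo $\mathbb K$.

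An ordinary operator $T$ is identified with $1\otimes T$, placed at the identity of $G$. Composing with it multiplies norms by at most $\|T\|$. Injective tensor products respect isometric embeddings, which has two consequences.

- If $N\subset N'$ isometrically, then $\mathbb B(M,N)\subset\mathbb B(M,N')$ isometrically.
- The norm of $\omega\in A\odot\Omega^k$ in $A\otimes_\varepsilon E^k$ is $\sup\|\omega(y)(\mathbf v)\|_A$, taken over $y\in Y$ and $|\mathbf v|\le1$. Thus multiplication $m_f$ by $f\in A\odot\Omega^0$ has norm at most $\|f\|_{C(Y,A)}$.

For $w=\sum f_g\,g\in\mathcal R$ define
$$\pi(w)=\sum(m_{f_g}\rho_g)\,g\in\mathbb B(E^k),\qquad\delta(w)=\sum\big((df_g\wedge)\rho_g\big)\,g\in\mathbb B(E^k,E^{k+1}).$$
The first formula also defines an element of $\mathbb B(D^k)$. In both cases $\pi$ is a unital homomorphism, because $\rho_gm_f=m_{\rho_gf}\rho_g$ for scalar $f$. The Leibniz rule gives
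$$d\,\pi(w)=\pi(w)\,d+\delta(w)\qquad\text{on }D^k.\tag{9}$$

Let $k\le n$. By (8) and unconditionality,
$$\|\pi(w)\|_{\mathbb B(E^k)}\le2\|w\|\qquad\text{if $w$ is supported in }\Sigma_0.\tag{10}$$
For $w=u_t$ or $v_t$ we have $\delta(w)=\sum_{U\in\mathcal U_0}(dy_U\wedge)\,\pi(\partial_Uw)$. So (1) and (10) give
$$\|\pi(w)\|\le2C,\qquad\|\delta(w)\|\le2C.\tag{11}$$

**Step 3: invertibility below degree $n$.** Let $0\le k<n$. We claim that $\pi(u_t)$ is invertible in $\mathbb B(D^k)$.

Give $D^k$ the equivalent norm $\max(\|\omega\|,\lambda\|d\omega\|)$, with $\lambda>0$. The injective norm on $A\odot D^k$ is given by the same formula. Let $w$ be $u_tv_t-1$ or $v_tu_t-1$. Applying (8) and (9) to each coefficient gives
$$\|\pi(w)\|_{\mathbb B(D^k)}\le2\|w\|+\lambda\|\delta(w)\|.$$
By (6), this is at most $\frac12$ for all $t$ if $\lambda$ is small. Hence $\pi(u_t)$ is invertible, with
$$\pi(u_t)^{-1}=\pi(v_t)\sum_{i\ge0}\pi(1-u_tv_t)^i.\tag{12}$$

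**Step 4: invertibility in degree $n$.** With $Q$ from Proposition 3, define for $k\ge1$
$$\sigma_k(w)=d\,\pi(w)\,Q\in\mathbb B(Z^k).$$
By (9), $\sigma_k(w)=\pi(w)+\delta(w)Q$ in $\mathbb B(Z^k,E^k)$, and its norm can be computed there.

Take $k=n$ and $w=u_t$ or $v_t$. Proposition 3(a) and (11) give $\|\delta(w)Q\|\le4C/\sqrt n$ and $\|\sigma_n(w)\|\le6C$. In $\mathbb B(Z^n,E^n)$ we have
$$\sigma_n(u_t)\sigma_n(v_t)-1=\pi(u_tv_t-1)+\pi(u_t)\delta(v_t)Q+\delta(u_t)Q\,\sigma_n(v_t).$$
By (6), (7) and (10), the norm of this element is at most
$$\frac14+\frac{8C^2}{\sqrt n}+\frac{24C^2}{\sqrt n}\le\frac12.$$
The same holds with $u_t$ and $v_t$ exchanged. So $\sigma_n(u_t)$ is invertible in $\mathbb B(Z^n)$.

**Step 5: the alternating product.** Let $0\le k<n$. By (5), the map $(\zeta,\zeta')\mapsto\zeta+Q\zeta'$ identifies $Z^k\oplus Z^{k+1}$ with $D^k$. Its inverse is $\omega\mapsto(\omega-Qd\omega,\,d\omega)$. In this decomposition
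$$\pi(w)=\begin{pmatrix}a_k(w)&b_k(w)\\ c_k(w)&\sigma_{k+1}(w)\end{pmatrix},$$
where, by (9),
$$a_k(w)=\pi(w)-Q\delta(w),\qquad b_k(w)=\pi(w)Q-Q\sigma_{k+1}(w),\qquad c_k(w)=\delta(w).$$
Set $\sigma_0(w)=1$. We claim that
$$b_k(w)\equiv0,\qquad a_k(w)\equiv\sigma_k(w)\qquad(w\in\mathcal R).\tag{13}$$

For $k=0$ this holds because $Z^0$ is one-dimensional. For $k\ge1$ we have $a_k(w)-\sigma_k(w)=-Q\delta(w)-\delta(w)Q$, and by linearity we may take $w=(a\otimes f)g$. Then both $b_k(w)$ and $a_k(w)-\sigma_k(w)$ have the form $(a\otimes T)g$, with $T$ an ordinary operator into $Z^k$. Regarded as an operator into $E^k$, this $T$ is a sum of two terms. Each term is a product of $Q$ with operators bounded in the supremum norms. So $T$ is compact by Proposition 3(a), and approximable as an operator into $Z^k$ by Proposition 3(b). This proves (13).

By (12) and (13), the upper right entry of $\pi(u_t)^{-1}$ lies in $\mathbb K$. Its upper left entry $\bar a_k(t)$ therefore satisfies $\bar a_k(t)\,a_k(u_t)\equiv1$. Put
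$$\Pi_k(t)=\begin{pmatrix}1&0\\-c_k(u_t)\bar a_k(t)&1\end{pmatrix}\pi(u_t)\qquad(0\le k<n).$$
This is a continuous path of invertibles in $\mathbb B(Z^k\oplus Z^{k+1})$, and
$$\Pi_k(t)\equiv\sigma_k(u_t)\oplus\sigma_{k+1}(u_t).$$
Put also $\Pi_{-1}(t)=1$ on $Z^0$ and $\Pi_n(t)=\sigma_n(u_t)$ on $Z^n$. The latter is invertible by Step 4.

Let $\Pi_{\rm ev}(t)$ and $\Pi_{\rm odd}(t)$ be the direct sums of the $\Pi_k(t)$ over the even and the odd $k$ in $\{-1,\dots,n\}$. Both act on
$$Z=Z^0\oplus Z^1\oplus\dots\oplus Z^n,$$
and both are congruent to $\sigma_0(u_t)\oplus\dots\oplus\sigma_n(u_t)$. Hence
$$W_t=\Pi_{\rm ev}(t)\,\Pi_{\rm odd}(t)^{-1}$$
is a continuous path in the group $\mathcal G$ of invertible elements of $1+\mathbb K(Z,Z)$.

**Step 6: the endpoints.** Since $u_1=1$, we have $W_1=1$.

At $t=0$ we have $\delta(u_0)=\delta(v_0)=0$. So $c_k(u_0)=0$, and $\pi(u_0)$ and $\pi(v_0)$ restrict to each $Z^k$. The restriction $\tau_k$ of $\pi(u_0)$ is invertible for $0\le k\le n$, by (6) and (10). Moreover $\tau_0=u_0$ in $\mathbb B(\mathbb C)=\mathcal A(G,A)$. Thus
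$$\Pi_{-1}(0)=1,\qquad\Pi_k(0)=\begin{pmatrix}\tau_k&b_k(u_0)\\0&\tau_{k+1}\end{pmatrix}\quad(0\le k<n),\qquad\Pi_n(0)=\tau_n.$$
Scale all the entries $b_k(u_0)$ linearly to zero. This preserves invertibility and changes nothing modulo $\mathbb K$. At the end, all $\tau_k$ with $k\ge1$ cancel in the alternating product. So $W_0$ is joined in $\mathcal G$ to $u_0\oplus1$, where $u_0$ acts on $Z^0$.

We have joined $u_0\oplus1$ to $1$ in $\mathcal G$. Approximate this path by a piecewise linear path $1+x_s$ in $\mathcal G$ with the same endpoints, such that at each vertex $x_s$ is a finite sum of terms $(a\otimes T)g$ with $T$ of finite rank.

Consider these finitely many operators $T$, together with the projection onto $Z^0$. There is a finite rank idempotent $q$ on $Z$ with $qT=Tq=T$ for all of them. To find it, let $N$ be the intersection of their kernels. Choose a finite-dimensional subspace $M$ containing their ranges with $M+N=Z$, and project onto $M$ along a closed complement contained in $N$.

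Then $q+x_s$ is a path of invertibles in
$$q\,\mathbb B(Z)\,q\cong M_m(\mathcal A(G,A)),\qquad m=\operatorname{rank}q.$$
In a basis adapted to the projection onto $Z^0$, it joins $\operatorname{diag}(u_0,1,\dots,1)$ to the identity. Hence $[u_0]=0$ in $\mathsf K_1(A)$. ∎

**Proof of Theorem C.** Let $Y$ be as in the theorem. Choose a continuous surjection $s$ from the Cantor set $\mathcal C$ onto $Y$, and put
$$X=\{x\in\mathcal C^G: s(x_g)=g^{-1}s(x_1)\text{ for all }g\},\qquad(hx)_g=x_{h^{-1}g}.$$
This is a nonempty totally disconnected compact metrizable $G$-space, and $x\mapsto s(x_1)$ is equivariant. Taking barycentres gives a continuous equivariant map $\mathrm{Prob}(X)\to Y$. So $A\to C(\mathrm{Prob}(X),A)$ factors through $C(Y,A)$. By Proposition 4, the map $\mathsf K_*(A)\to\mathsf K_*(C(Y,A))$ is injective, for every $A$.

Let $B$ be the mapping cone of $A\to C(Y,A)$. Then $C(Y,B)$ is the mapping cone of the map $C(Y,A)\to C(Y\times Y,A)$ induced by a coordinate projection. By convexity that projection is an equivariant homotopy equivalence, with the diagonal as homotopy inverse. So $\mathsf K_*(C(Y,B))=0$. Injectivity for $B$ gives $\mathsf K_*(B)=0$, which proves the theorem. ∎

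*Remark.* Estimate (10) is where unconditionality is essential. It has no analogue for C\*-crossed products, because the spaces $E^k$ are not Hilbert spaces. This is why property (T) is no obstruction.

## 6. The assembly maps

We use three published results. All C\*-algebras in this section are separable.

**(L)** (Lafforgue [L1, §§1.5–1.7].) For every unconditional completion, $\mathsf K_*$ is a functor on Kasparov's category $KK^G$, and $\mu_{\mathcal A}$ is a natural transformation on that category. The map $\mu^A_{\mathcal A}$ is bijective if $A$ is a proper $G$-C\*-algebra. If $\mathbb C[G]\to C_r^*G$ extends continuously to $i\colon\mathcal A(G)\to C_r^*G$, then $\mu_r=i_*\circ\mu^{\mathbb C}_{\mathcal A}$.

**(T)** (Tu [Tu].) Let $Y$ be a compact metrizable $G$-space. Suppose the groupoid $Y\rtimes G$ has a continuous proper function of conditionally negative type. Then the identity of $C(Y)$ factors through a proper algebra in $KK^{Y\rtimes G}$. In particular, it factors in $KK^G$ through a proper $G$-C\*-algebra.

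**(MN)** (Meyer and Nest [MN, §§4–5].) Call $A$ *weakly contractible* if it is zero in $KK^F$ for every finite subgroup $F\le G$. The functor $K_*^{\rm top}(G;-)$ on $KK^G$ is homological, commutes with countable direct sums, and vanishes on weakly contractible algebras. For every $A$ there is a morphism $\tilde A\to A$ in $KK^G$ with weakly contractible cone, where $\tilde A$ lies in the localizing subcategory generated by the algebras induced from finite subgroups.

### Proof of Theorem A for coarsely embeddable groups

We recall a construction from [STY]. Let $b$ be a coarse embedding of $G$ into Hilbert space, for a proper right-invariant metric on $G$. Put
$$\varphi_g(x)=\|b(x)-b(g^{-1}x)\|^2.$$
Each $\varphi_g$ is a bounded function on $G$, and $\inf_x\varphi_g(x)\to\infty$ as $g\to\infty$. Let $Y$ be the state space of the unital C\*-subalgebra of $\ell^\infty(G)$ generated by the left translates of all the $\varphi_g$. It is a metrizable compact convex $G$-space. The function $(y,g)\mapsto y(\varphi_g)$ on $Y\rtimes G$ is continuous, proper and of conditionally negative type.

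By (T), $C(Y,A)=C(Y)\otimes A$ is a retract in $KK^G$ of a proper algebra. So by (L), the bottom map in the commutative square
$$\begin{array}{ccc}
K_*^{\rm top}(G;A)&\xrightarrow{\ \mu_{\mathcal A}\ }&\mathsf K_*(A)\\
\downarrow&&\downarrow\\
K_*^{\rm top}(G;C(Y,A))&\xrightarrow{\ \mu_{\mathcal A}\ }&\mathsf K_*(C(Y,A))
\end{array}$$
is bijective. Each finite subgroup fixes a point of $Y$, and $Y$ contracts equivariantly to that point. Thus $A\to C(Y,A)$ has weakly contractible cone, and the left map is bijective by (MN). The right map is bijective by Theorem C. Hence so is the top map. ∎

### Proof of Theorem A in general

This step adapts the idea of [BEL] to arbitrary completions. Let $G=\varinjlim G_i$ with each $G_i$ coarsely embeddable, and let $q_i\colon G_i\to G$ be the canonical maps. The norm
$$\|f\|_{\mathcal A_i}=\big\|(q_i)_*|f|\big\|_{\mathcal A}$$
defines an unconditional completion of $\mathbb C[G_i]$. For each $G$-C\*-algebra $A$, the map $q_i$ induces a contractive homomorphism $\mathcal A_i(G_i,A)\to\mathcal A(G,A)$.

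Every class in $K_1(\mathcal A(G,A))$ comes from some $K_1(\mathcal A_i(G_i,A))$. To see this, pass to matrices and represent the class by $1+x$ with $x$ finitely supported. Choose a finitely supported $x'$ with
$$\|x+x'+xx'\|<1,\qquad\|x+x'+x'x\|<1.$$
Let $\Sigma$ be a finite set containing the identity and both supports. For large $i$ it lifts bijectively to a set $\tilde\Sigma\subset G_i$ containing the identity, such that $q_i$ is injective on $\tilde\Sigma\tilde\Sigma$. The corresponding lifts of $x$ and $x'$ satisfy the same two inequalities. So the lift of $1+x$ is invertible.

Suppose $A$ is weakly contractible for $G$. Then it is weakly contractible for each $G_i$, since $q_i$ sends finite subgroups to finite subgroups. By the case already proved and (MN), $K_*(\mathcal A_i(G_i,A))=0$. Hence $\mathsf K_1(A)=0$. Applying this to the suspension of $A$ gives $\mathsf K_0(A)=0$. So $\mu_{\mathcal A}$ is bijective on weakly contractible algebras.

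The functor $\mathsf K_*$ is homological by Section 2. It commutes with countable direct sums by continuity of K-theory. Thus the algebras on which $\mu_{\mathcal A}$ is bijective form a localizing subcategory of $KK^G$. It contains the weakly contractible algebras. By (L) it also contains the algebras induced from finite subgroups, which are proper. By (MN), it contains every $A$. ∎

### Proof of Theorem B

Let $G$ have RD with respect to a length function $\ell$. For large $s$, a constant multiple of $\|(1+\ell)^sf\|_2$ is a submultiplicative norm. Its completion $H^s(G)$ is a dense subalgebra of $C_r^*G$, and the inclusion induces an isomorphism on K-theory [L2, Proposition 1.2]. This completion is unconditional. By Theorem A and (L), $\mu_r$ is the composite of two isomorphisms
$$K_*^{\rm top}(G)\to K_*(H^s(G))\to K_*(C_r^*G).\qquad∎$$

### Proof of the Corollary

Both RD and coarse embeddability pass to subgroups. Exact groups, equivalently groups with property A, are coarsely embeddable [Yu, HR]. So in cases 1–3 it suffices to check the hypotheses of Theorem B for the ambient groups.

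1. Mapping class groups are exact [Ki, Ha] and have RD [BM]. This includes the version fixing the boundary pointwise, which embeds in the mapping class group of a larger surface without boundary.
2. Coarse median groups of finite rank have property A [SW] and RD [Bo]. Hierarchically hyperbolic groups are coarse median of finite rank [BHS].
3. Coarse embeddability and RD pass from the peripheral subgroups to the whole group, by [DG] and [DS] respectively.

A lacunary hyperbolic group is a directed colimit of hyperbolic groups (see [AF, §2]), so it lies in $\mathcal E$. Finally, for a torsion-free group, surjectivity of $\mu_r$ implies that $C_r^*G$ has no nontrivial idempotents [Va, §4.1]. ∎
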